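\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,times}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{rem}[thm]{Remark}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\F{\mathbb F}
\def\P{\mathbb P}\def\D{\mathbb D}\def\Gm{\mathbb G_{\mathrm m}}
\def\O{\mathscr O}\def\hO{\widehat{\mathscr O}}
\def\cX{\mathscr X}\def\cC{\mathscr C}\def\cF{\mathscr F}
\def\CH{\mathrm{CH}}\def\Pic{\mathrm{Pic}}\def\Hom{\mathrm{Hom}}
\def\Tr{\mathrm{Tr}}\def\inv{\mathrm{inv}}\def\curv{\mathrm{curv}}
\def\Fil{\mathrm{Fil}}\def\dR{\mathrm{dR}}\def\an{\mathrm{an}}
\def\corank{\operatorname{corank}}\def\ol{\overline}\def\ot{\otimes}
\def\lra{\longrightarrow}
\begin{document}
\title{The corank of the $p$-primary torsion in the Chow group of $0$-cycles
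on surfaces over $p$-adic local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Let $K$ be a finite extension of $\Q_p$. Asakura and Saito \cite{AS} computed the corank
of $\CH_0(X)[l^\infty]$, $l\ne p$, for a generic surface $X\subset\P^3_K$ of degree at least $5$
with good reduction. For $l=p$, Asakura \cite{A} constructed a quintic surface over $\Q_p$
for which the corank is at least one over every $K$. It has a hyperplane section with four nodes,
a specially chosen reduction, and $43$ algebraically independent parameters.
To our knowledge this construction is the only known source of infinite $p$-primary torsion on surfaces.

We prove that the $p$-primary torsion is infinite for \emph{every} generic surface of degree at least $5$,
whatever its reduction, and we determine its corank. As in \cite{AS}, generic means that the ratios of the
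coefficients are algebraically independent over $\Q$. This excludes a set of equations of measure zero.

\begin{thm}[Theorem \ref{generic}]\label{intro1}
Let $X\subset\P^3_K$ be a generic surface of degree $d\ge5$, and put $\delta_d=(d-1)(5d^2-13d+12)/6$.
There is an integer $r\geq1$ such that
\begin{align*}
\CH_0(X)[p^\infty]&\cong(\Q_p/\Z_p)^{\delta_d[K:\Q_p]+r-1}\oplus(\text{finite group}),\\
\CH_0(X)[l^\infty]&\cong(\Q_l/\Z_l)^{r-1}\oplus(\text{finite group})\qquad(l\neq p).
\end{align*}
If $X$ has a smooth projective model with special fiber $Y$, then $r$ is the rank of $\Pic(Y)$.
\end{thm}
For quintics the corank is $48[K:\Q_p]+r-1$. The same formula holds for the surface of \cite{A}.
We also show that one transcendental parameter is enough.

\begin{thm}[Theorem \ref{explicit}]\label{intro2}
Let $t\in\Q_p$ be transcendental over $\Q$, and let $X$ be the quintic surface
$$y(x^2-y^2)(x^2-ty^2)=z^5-zw^4-w^5.$$
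Then $\CH_0(X_K)[p^\infty]$ has corank at least $21[K:\Q_p]$ for every $K$.
\end{thm}
We do not know an example defined over a number field.

The starting point, as in \cite{AS} and \cite{A}, is Bloch's exact sequence
\begin{equation}\label{bloch}
0\to\CH^2(X,1)\ot\Q_l/\Z_l\to\CH^2(X,1;\Q_l/\Z_l)\to\CH_0(X)[l^\infty]\to0 .
\end{equation}
Hodge theory shows that the first term is small. Both papers then bound the middle term from below
through the boundary map $\partial$ to the special fiber. For $l=p$ this misses the kernel of $\partial$,
which turns out to grow with $K$. Our main result computes the middle term for all surfaces.

\begin{thm}[Theorem \ref{main}]\label{intro3}
Let $X$ be a smooth projective geometrically connected surface over $K$, with second Betti number $b_2$
and geometric genus $p_g$. The corank $r(X)$ of $\CH^2(X,1;\Q_l/\Z_l)$ is the same for all $l\ne p$, and
$$\corank\CH^2(X,1;\Q_p/\Z_p)=[K:\Q_p](b_2-p_g)+r(X).$$
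\end{thm}

We construct cycles by Asakura's method: a $\Z_p$-linear relation among points of a Jacobian gives
a rational function modulo $p^n$ for each $n$. Instead of a single nodal curve we use all the smooth
members of a linear system, and we argue by duality. A class $\alpha\in H^3(X,\Q_p(1))$ which
annihilates these cycles produces a function on a small bidisc in $X$. The restriction of this function
to each curve is an abelian integral, twisted by an $\Omega^1$-torsor attached to $\alpha$. We prove that
the differential of such a function is algebraic, and this forces $\alpha$ to be a de Rham class.
The same algebraicity statement determines the image of $\partial$. For $l\ne p$ that image is known
from the theorem of Saito and Sato \cite{SS1}, whose $p$-primary version was the missing step in \cite{A}.

The number $\delta_d[K:\Q_p]+r-1$ already appears at the end of \cite[\S3]{AS}, as a lower bound for
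the codimension of the image of the regulator in $H^1_g$. Our torsor is a sheaf version of the dual
exponential map, and its curvature is modelled on Besser's log functions \cite{Bes}. Testing a class on
all curves is an idea from Wiesend's class field theory \cite{KS}.

We fix notation in \S\ref{prelim}. The kernel of $\partial$ is bounded from below in \S\ref{kernel}.
In \S\ref{corank} we compute the image of $\partial$ and prove the matching upper bound.
The surfaces with infinite torsion are treated in \S\ref{surfaces}.

\section{Preliminaries}\label{prelim}
Let $R$ be the ring of integers of $K$ and $\F$ its residue field. We put $\Tr=\Tr_{K/\Q_p}$ and
$\Lambda_l=\Q_l/\Z_l$. Cohomology with $\Z_p$- or $\Q_p$-coefficients is continuous \'etale cohomology.
Throughout, $X$ is a smooth projective geometrically connected surface over $K$, and
$$V=H^2(\ol X,\Q_p),\qquad e(X)=[K:\Q_p](b_2-p_g),\qquad N_l(X)=\CH^2(X,1;\Lambda_l).$$
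We often use Mattuck's theorem \cite{Ma}: the logarithm of an abelian variety $A$ maps $A(K)$
onto a lattice of $\mathrm{Lie}\,A$, with finite kernel.

\subsection{$\CH^2(X,1)$ and duality}
The group $\CH^2(X,1;\Z/n)$ is the middle homology of the Gersten complex
$$K_2(K(X))/n\lra\bigoplus_{C\subset X}K(C)^\times/n\lra Z_0(X)/n.$$
By the theorems of Bloch--Ogus and Merkurjev--Suslin, it is the subgroup of $H^3(X,\Z/n(2))$ of classes
supported on a curve. Equivalently, it consists of the Zariski locally trivial classes (see \cite[\S2]{AS}).

Poincar\'e duality and local duality give a perfect pairing between the finite groups $H^3(X,\Z/n(2))$
and $H^3(X,\Z/n(1))$. For any closed curve $Z\subset X$ they identify the dual of $H^3_Z(X,\Z/n(2))$
with $H^3(Z,\Z/n(1))$. For a subgroup $M\subset N_p(X)$, let $M^\perp\subset H^3(X,\Q_p(1))$ be the span
of the annihilator of $M$ in $H^3(X,\Z_p(1))$. Then $\corank M$ is the codimension of $M^\perp$.

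\subsection{Boundary map}\label{boundary}
A \emph{model} of $X$ is an integral projective flat $R$-scheme $\cX$ with generic fiber $X$.
Let $Y$ be its reduced special fiber. The Gersten complex of $\cX$ gives an exact sequence
\begin{equation}\label{loc}
N_l(X)\overset{\partial}{\lra}\CH_1(Y)\ot\Lambda_l\lra\CH_1(\cX)\ot\Lambda_l .
\end{equation}
To compute $\partial\sum(C,f)$, take the divisor of each $f$ on a regular model $\cC\to\cX$ of the
normalization of $C$, push it forward, and sum.

We call $\cX$ an \emph{snc model} if it is regular and $Y=\bigcup Y_i$ has simple normal crossings.
Then $\CH_1(Y)$ is a quotient of $\bigoplus\Pic(Y_i)$, so it is finitely generated. We put
$$\CH_1(Y)^0=\{z\in\CH_1(Y)\mid (z\cdot Y_i)_\cX=0\text{ for all }i\},\qquad r(\cX)=\operatorname{rank}\CH_1(Y)^0.$$
If $\cX$ is smooth, $r(\cX)$ is the rank of $\Pic(Y)$. Every model $\cX_0$ admits a projective birational
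morphism $\cX_1\to\cX_0$ from an snc model of a surface $X_1$ (\cite{CP}, \cite[Prop.~2.14]{B7}).
The surface $X_1$ is obtained from $X$ by successively blowing up closed points.

\subsection{Bloch--Kato subspaces}\label{BK}
Mattuck's theorem and local duality give $H^2(K,H^1(\ol X,\Q_p(1)))=0$. Hence the Hochschild--Serre
spectral sequence identifies
$$F^1:=\ker\big(H^3(X,\Q_p(1))\to H^3(\ol X,\Q_p(1))\big)=H^1(K,V(1)).$$
The transpose of the inclusion of $F^1$ is the edge map $H^3(X,\Q_p(2))\to H^1(K,V(2))$.
Composing it with the cycle class gives the regulator on $\CH^2(X,1)$.

Let $W$ be a de Rham representation. By \cite[\S3]{BK}, $H^1_e(K,W)$ is the image of the exponential map on
$D_\dR(W)/\Fil^0$, which is injective if $D_{\mathrm{cris}}(W)^{\varphi=1}=0$. Moreover $H^1_e(K,W)$ is the
exact annihilator of $H^1_g(K,W^*(1))$. The $p$-adic monodromy-weight conjecture is known for semistable
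surfaces \cite{Mo,Na}. With \cite{dJ} and \cite{Ts}, it shows that $N$ is injective on the weight $4$ part of
$D_{\mathrm{pst}}(V)$. Therefore $D_{\mathrm{cris}}(V(2))^{\varphi=1}=0$. For a direct summand $W$ of $V$ we get
\begin{equation}\label{dim}
\dim H^1_e(K,W(2))=[K:\Q_p]\dim_K D_\dR(W)/\Fil^2 .
\end{equation}
In particular $H^1_g(K,V(1))$ has codimension $e(X)$ in $F^1$.

\section{Kernel of the boundary map}\label{kernel}
\subsection{Statement}
Fix a model $\cX$ and a very ample line bundle $L$ on $X$ with
\begin{equation}\label{van}
H^i(X,\Omega^1_X\ot L^{-k})=0\qquad(i\le1,\ k\ge1).
\end{equation}
Let $I\subset N_p(X)$ be the kernel of $\partial$. Let $I'$ be the sum of $I$ and the image of
$K^\times\ot\Lambda_p$ under the product with $[L]$.

\begin{thm}\label{deRham}
We have $(I')^\perp\cap F^1\subset H^1_g(K,V(1))$.
\end{thm}

\begin{cor}\label{lower}
\begin{enumerate}
\item[(1)] $\corank I\ge e(X)$.
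\item[(2)] Let $W$ be a quotient of $V$ such that the regulator $\CH^2(X,1)\to H^1(K,W(2))$ is zero.
Then $\corank\CH_0(X)[p^\infty]\ge\dim H^1_e(K,W(2))$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) Let $V_0\subset V$ be the orthogonal complement of $[L]$. Elements of $(I')^\perp$ annihilate
$H^1(K,\Q_p(1))\cdot[L]$, so $(I')^\perp\cap F^1\subset H^1_g(K,V_0(1))$. By \eqref{dim} the latter has codimension
$$(1+[K:\Q_p])+(e(X)-[K:\Q_p])=e(X)+1$$
in $F^1$. Since $R^\times\cdot[L]$ has zero boundary, $I'/I$ has corank at most one.

(2) The image of $H^1(K,W^*(-1))$ in $F^1$ lies in $(\CH^2(X,1)\ot\Lambda_p)^\perp$, whereas
$N_p(X)^\perp\cap F^1\subset H^1_g$. By \eqref{bloch}, the corank is at least the rank of
$H^1(K,W^*(-1))\to F^1/H^1_g$. The transposed map $H^1_e(K,V(2))\to H^1(K,W(2))$ has image $H^1_e(K,W(2))$.
\end{proof}
The proof of Theorem \ref{deRham} occupies the remainder of this section.

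\subsection{Cohomology of discs}
Let $\D$ be the closed unit disc over $K$ with coordinate $T$, and put $\D'=\{|T|\le|p^2|\}$.
A \emph{disc} on a smooth curve $C$ is an open immersion $\D\to C^\an$. Its \emph{core} is the image of $\D'(K)$.
Let $\lambda\in H^1(K,\Z_p)$ be the logarithm of the cyclotomic character, and write $\kappa(f)$ for the
Kummer class of a unit $f$. Choose the sign of $\inv:H^2(K,\Q_p(1))\cong\Q_p$ so that
$\inv(\kappa(f)\cup\lambda)=\Tr\log f$ for $f\in R^\times$.

We use the sheaves $\hO(j)$ and $\cF=\Fil^1\mathbb B_\dR/\Fil^3\mathbb B_\dR$ on the $v$-site of $K$.
Their $v$-cohomology agrees with their pro-\'etale cohomology, because $\hO$ is acyclic on affinoid
perfectoids in both topologies \cite{Sch2}. Let $Z$ be a smooth rigid space over $K$, and let $\nu$ be the
projection to its \'etale site. The Poincar\'e lemma and the computation of the cohomology of $\O\mathbb B_\dR$
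in \cite[6.13--6.16]{Sch1} give the following, functorially in $Z$.
\begin{itemize}
\item $R^q\nu_*\hO(j)=\Omega^j_Z$ for $q=j,j+1$, and it is zero for other $q$. The two nonzero
sheaves are identified by $\cup\lambda$.
\item The connecting maps of $0\to\hO(2)\to\cF\to\hO(1)\to0$ are $\pm d$.
\item The map $\Q_p(1)\to\cF\to\hO(1)$ sends $\kappa(f)$ to $\pm d\log f$.
\end{itemize}
Thus $\beta\in H^2(Z,\Q_p(1))$ has an associated form $\eta(\beta)\in H^0(Z,\Omega^1)$.
We fix the sign by $\eta(\kappa(f)\cup\lambda)=d\log f$.

\begin{lem}\label{disc}
\begin{enumerate}
\item[(1)] Every class in $H^3(\D\times\D,\Q_p(1))$ vanishes on $\D'\times\D'$.
\item[(2)] For $\beta\in H^2(\D,\Q_p(1))$ and $w,w'\in\D'(K)$ we have
$$\inv\,\beta(w)-\inv\,\beta(w')=\Tr\int_{w'}^w\eta(\beta).$$
\end{enumerate}
\end{lem}
\begin{proof}
Let $S$ be $\mathrm{Spa}\,K$ or $\D$, and let $\pi:S\times\D\to S$ be the projection. The stalks of
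$R^q\pi_*\mu_{p^n}$ are the cohomology groups of a closed disc over a complete algebraically closed field
\cite[2.6.1, 3.2]{Hu}. They vanish for $q\ge2$ and are given by units for $q=1$ \cite[\S6.1]{Be}.
The zero section therefore splits $R\pi_*\mu_{p^n}$ as $\mu_{p^n}\oplus(\mathscr U/p^n)[-1]$, compatibly in $n$.
Here $\mathscr U$ is the sheaf of restricted series $1+\sum_{k\ge1}a_kT^k$ with $a_k$ topologically nilpotent.

Put $T'=T/p^2$ and $\mathscr M=T'\O^+\langle T'\rangle$. Restriction of $\mathscr U$ to $\D'$ is the composite
of $p^{-2}\log:\mathscr U\to\mathscr M$ and $m\mapsto\exp(p^2m)$. So the restriction from $S\times\D$ to
$S\times\D'$, on the part of $H^q(-,\Q_p(1))$ which vanishes on the zero section, factors through
$$M^{q-1}:=H^{q-1}\big(R\varprojlim R\Gamma(S,\mathscr M/p^n)\big)\ot\Q,\qquad
\mathscr M/p^n=\bigoplus_{k\ge1}(\O^+/p^n)T'^k.$$
Let $\check C^\bullet$ be the \v Cech complex of $\hO$ for an affinoid perfectoid pro-\'etale Galois cover of $S$.
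It is a complex of Banach spaces which computes $H^*(S,\hO)$, and its unit ball almost computes $H^*(S,\hO^+)$.
Hence $M^\bullet$ is the cohomology of the complex of null sequences in $\check C^\bullet$.
By the open mapping theorem, passing to null sequences preserves exactness. We have
$H^1(S,\hO)=\O(S)\lambda$ and $H^2(S,\hO)=0$. It follows that $M^1=T'\O(S)\langle T'\rangle\lambda$ and $M^2=0$.

Applying $M^2=0$ for both choices of $S$, and using $H^3(K,\Q_p(1))=0$, we get (1).
The formula for $M^1$ with $S=\mathrm{Spa}\,K$ gives $g\in T'K\langle T'\rangle$ such that
$$\beta|_{\D'}=\beta(0)+p^{-n}\kappa(\exp p^ng)\cup\lambda\qquad(n\gg0).$$
Then $\eta(\beta)=dg$ on $\D'$ and $\inv\,\beta(w)=\inv\,\beta(0)+\Tr\,g(w)$. This proves (2).
\end{proof}

\subsection{The torsor attached to a class}\label{torsor}
A \emph{torsor with curvature} on $Z$ is an $\Omega^1_Z$-torsor $P$ with a map $\curv:P\to\Omega^2_Z$ such that
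$\curv(\sigma+\eta)=\curv(\sigma)+d\eta$. A section is \emph{flat} if its curvature is zero.
A morphism $Z'\to Z$ of smooth spaces induces a torsor with curvature $P_{Z'}$ under $\Omega^1_{Z'}$.

On the $v$-site choose an injective resolution $A^\bullet$ of $\Q_p(1)$, an exact sequence
$0\to B_2^\bullet\to B^\bullet\to B_1^\bullet\to0$ of injective resolutions of $\hO(2)$, $\cF$, $\hO(1)$,
and a map $A^\bullet\to B^\bullet$ extending $\Q_p(1)\to\cF$. Represent $\alpha\in H^3(X,\Q_p(1))$ by a cocycle
$a\in A^3(X^\an)$. We also write $a$ for its images. Let $P$ be the \'etale sheaf on $X^\an$ associated with
$$U\longmapsto\{b\in B_1^2(U)\mid db=a|_U\}/dB_1^1(U).$$
As $R^3\nu_*\hO(1)=0$, it is a torsor under $R^2\nu_*\hO(1)=\Omega^1$. If $\tilde b\in B^2$ lifts $b$, then
$d\tilde b-a$ is a cocycle in $B_2^3$. Its class in $R^3\nu_*\hO(2)=\Omega^2$, with the appropriate sign,
defines a curvature on $P$. The same construction on a smooth space $Z\to X^\an$ gives $P_Z$.
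A cochain $c\in A^2(Z)$ with $dc=a|_Z$ defines a flat section of $P_Z$. For two such cochains $c,c'$,
the sections differ by $\eta([c-c'])$.

\begin{lem}\label{flat}
If $\alpha\in F^1$ and $P$ has a global flat section, then $\alpha\in H^1_g(K,V(1))$.
\end{lem}
\begin{proof}
The class of $P$ is the image of $\alpha$ in $H^1(X,R^2\nu_*\hO(1))$. It is zero, so the image of $\alpha$ in
$H^3(X,\hO(1))$ comes from $H^2(X,\Omega^1)$. This group injects into $H^3(X_{\C_p},\hO(1))$, because the
Hodge--Tate spectral sequence degenerates. Since $\alpha$ vanishes on $X_{\C_p}$, we get $a=db$ with $b\in B_1^2(X^\an)$.

Global $1$-forms are closed, so all global sections of $P$ are flat. In particular $b$ is flat, and the class
of $d\tilde b-a$ in $H^3(X,\hO(2))$ comes from $H^1(X,\Omega^2)$. This group injects into $H^3(X_{\C_p},\hO(2))$,
and then into $H^3(X_{\C_p},\cF)$, since
$$H^q(X_{\C_p},\cF)=H^q(\ol X,\Q_p)\ot\Fil^1B_\dR/\Fil^3B_\dR$$
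by \cite[Thm.~5.1, Thm.~8.8]{Sch1}. Using again that $\alpha$ vanishes on $X_{\C_p}$, we see that it vanishes in $H^3(X,\cF)$.

By the Hochschild--Serre spectral sequence, $\alpha$ vanishes in $H^1(K,V\ot\Fil^1B_\dR/\Fil^3B_\dR)$.
For $j\ge3$ the representation $V\ot\C_p(j)$ is a sum of positive twists of $\C_p$, so it has no Galois cohomology.
Hence $\alpha$ vanishes in $H^1(K,V\ot\Fil^1B_\dR)$, and a fortiori in $H^1(K,V(1)\ot B_\dR)$.
\end{proof}

\subsection{Functions which are abelian integrals on every curve}
\begin{prop}\label{alg}
Let $P$ be a torsor with curvature on $X^\an$. Let $U$ be an open neighborhood of $o\in X(K)$, let
$\sigma_U\in P(U)$ be flat, and let $h:U(K)\to\Q_p$ be any function. Suppose that every smooth $C\in|L|$
carries a global section $\sigma_C$ of $P_C$ such that
\begin{equation}\label{hyp}
h(w)-h(w')=\Tr\int_{w'}^w(\sigma_C-\sigma_U)
\end{equation}
whenever $w,w'$ lie in the core of a disc on $C$ contained in $U$. Then $P$ has a global flat section $\sigma$
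such that $h(w)=h(o)+\Tr\int_o^w(\sigma-\sigma_U)$ near $o$.
\end{prop}
\begin{proof}
Choose $s_0,s_1,s_2\in H^0(X,L)$ without common zero, such that $x=s_1/s_0$ and $y=s_2/s_0$ are local
coordinates centered at $o$ and the curves $s_1=0$ and $s_2=0$ are smooth. For small $m,c\in K$, the members
$\{x=c\}$ and $C_{m,c}=\{y=mx+c\}$ of $|L|$ are smooth.

Let $\cC\to\Delta$ be the family of smooth curves over a small closed disc in a pencil of $|L|$.
The push-out of $P_\cC$ to $\Omega^1_{\cC/\Delta}$ has a class in $H^1(\cC,\Omega^1_{\cC/\Delta})=\O(\Delta)$.
This class vanishes at all $K$-points, so the push-out has a section $\sigma_0$. With a basis
$\omega_1,\dots,\omega_g$ of the relative $1$-forms we can write
\begin{equation}\label{pencil}
\sigma_{C_t}=\sigma_0+\sum_ja_j(t)\omega_j\qquad(t\in\Delta(K),\ a_j(t)\in K).
\end{equation}

\emph{Step 1: $h$ is $\Q_p$-analytic near $o$.}
Apply \eqref{pencil} to the pencil $y=t$. Let $G_0$ and $G_j$ be the primitives with respect to $x$ of
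$\sigma_0-\sigma_U$ and $\omega_j$ which vanish at $x=0$. The horizontal lines of a small bidisc in $U$ are discs
on the members of the pencil. So on a smaller bidisc \eqref{hyp} gives
$$h(x,y)=h(0,y)+\Tr\Big(G_0(x,y)+\sum_ja_j(y)G_j(x,y)\Big).$$
A nontrivial $K$-linear combination of the $G_j(x,0)$ is nonconstant. Its values contain an open subset of $K$,
so their traces are not all zero. We can therefore choose small $x_k\in K$ such that the vectors
$(G_j(x_k,0))_j$ form a $\Q_p$-basis of $K^g$. By \eqref{hyp} for the vertical lines, $h(0,y)$ and the $h(x_k,y)$
are $\Q_p$-analytic in $y$. By Cramer's rule the $a_j(y)$ are $\Q_p$-analytic near $0$. Hence so is $h$ near $o$.

\emph{Step 2: $h=h(o)+\Tr\,G$ near $o$, with $G$ analytic over $K$.}
Expand $h$ as a power series in the conjugates $x_\tau,y_\tau$, where $\tau$ runs over the embeddings of $K$ in $\ol\Q_p$.
On each $C_{m,c}$, the function $h$ is locally a constant plus the trace of a $K$-analytic function. Hence
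$$(\partial_{x_\tau}+\tau(m)\partial_{y_\tau})(\partial_{x_{\tau'}}+\tau'(m)\partial_{y_{\tau'}})h=0\qquad(\tau\ne\tau')$$
near $o$, for all small $m$. The pairs $(\tau(m),\tau'(m))$ are Zariski dense in the plane. So no monomial of $h$
involves two different embeddings, and Galois invariance gives the assertion.

Put $\sigma=\sigma_U+dG$. This is a flat section of $P$ on a bidisc $B$ about $o$. By \eqref{hyp} it induces
$\sigma_C$ on $C\cap B$ for every smooth $C\in|L|$, at least near the $K$-points.

\emph{Step 3: let $C=C_{m,c}$ with $m,c$ small. Then $\sigma|_{C\cap B}$ extends to $C$ as a section of the
$\Omega^1_X|_C$-torsor $P|_C$.}
The lifts of $\sigma_C$ to $P|_C$ form a torsor $Q$ under the conormal bundle $L^{-1}|_C$.
Let $s=s_2-ms_1-cs_0$ be the equation of $C$. For $i=0,1$, let $\cC_i\to\Delta$ be the family $s=ts_i$.
Take a $K$-point $w\in C\cap B$ with $x(w)\ne0$. Both maps $\cC_i\to X$ are local isomorphisms at $w$.

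Near $w$, the analytic section $\sigma$ induces \eqref{pencil} on the fibers of $\cC_i$. Evaluating at $g$ suitable
points and using Cramer's rule, we see that the $a_j(t)$ are $K$-analytic near $0$. After shrinking $\Delta$,
\eqref{pencil} is therefore an analytic relative section on all of $\cC_i$. Its lifts to $P_{\cC_i}$ form a torsor
under $\O\,dt$. The restriction $Q_i$ of this torsor to $C$ is the push-out of $Q$ along $s_i:L^{-1}|_C\to\O_C$.
Write the curvature of a lift as $k\wedge dt$. Changing the lift by $u\,dt$ changes $k$ by the relative
differential of $u$. We thus obtain maps
$$k_i:Q_i\lra\Omega^1_C,\qquad k_i(q+u)=k_i(q)+du,$$
defined on all of $C$. Since $\sigma$ is flat, $k_i(s_i\sigma)=0$ near $w$.

Choose a meromorphic section $q$ of $Q$ on $C$, and write $\sigma|_C=q+\xi$ near $w$. The forms
$d(s_i\xi)=-k_i(s_iq)$ extend meromorphically to $C$. Since $s_1\xi=x\,s_0\xi$, so does
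$$s_0\xi\,dx=d(s_1\xi)-x\,d(s_0\xi).$$
Hence $\sigma|_C$ extends to a meromorphic section of $Q$, and $k_i(s_i\sigma)=0$ holds on all of $C$.
If a function has a pole, so does its differential. It follows that $s_0\sigma$ and $s_1\sigma$ are regular.
As $s_0$ and $s_1$ have no common zero on $C$, the section $\sigma|_C$ is regular.

\emph{Step 4: conclusion.}
By \eqref{van} and GAGA, $\sigma|_{C_{m,c}}$ extends uniquely to a section $\sigma_{m,c}\in P(X)$.
Put $\eta_{m,c}=\sigma_{m,c}-\sigma_{0,0}\in H^0(X,\Omega^1)$. As cotangent vectors of $X$,
$$\eta_{m,c}(x,mx+c)=(\sigma-\sigma_{0,0})(x,mx+c).$$
By \eqref{van}, a global $1$-form is determined by its values at finitely many points of $C_{0,0}\cap B$.
So $\eta_{m,c}$ is analytic in $(m,c)$ near $0$. The operator $\partial_m-x\partial_c$ kills $mx+c$.
Applying it to the last identity gives
$$s_0\,\partial_m\eta_{m,c}=s_1\,\partial_c\eta_{m,c}\quad\text{in }H^0(C,\Omega^1_X\ot L|_C),\qquad C=C_{m,c}.$$
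Hence $\partial_c\eta_{m,c}|_C=s_0\zeta$ and $\partial_m\eta_{m,c}|_C=s_1\zeta$ for some
$\zeta\in H^0(C,\Omega^1_X\ot L^{-1}|_C)$. This group is zero by \eqref{van}. So both derivatives vanish on $C$,
and hence on $X$. Thus $\eta_{m,c}=0$, and $\sigma=\sigma_{0,0}$ near $o$. The curvature of $\sigma_{0,0}$ vanishes
near $o$, hence everywhere.
\end{proof}

\subsection{Proof of Theorem \ref{deRham}}
For a regular model $\cC$ of a curve, let $\Pic^0(\cC)$ be the group of divisor classes of degree zero on every
vertical curve. We write $\ol w$ for the closure in $\cC$ of a point $w$.

\begin{lem}\label{contract}
Let $C\to X$ be a morphism from a smooth projective curve. Take a disc on $C$ whose image specializes to
a single closed point of $Y$. On every sufficiently fine regular model $\cC\to\cX$ of $C$, and for all $w,w'$
in the core, there is a vertical divisor $\Phi$, contracted in $\cX$, with $\ol w-\ol{w'}+\Phi\in\Pic^0(\cC)$.
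\end{lem}
\begin{proof}
If $\cC$ is fine enough, the disc is the generic fiber of an open formal subscheme $\mathscr W$ of the completion of $\cC$.
The coordinate $T$ gives a morphism $\mathscr W\to\mathrm{Spf}\,R\langle T\rangle$. It is an isomorphism on generic
fibers, so it is proper. The preimage $E$ of the origin of $\mathbb A^1_\F$ is therefore complete, and hence closed
in the special fiber of $\cC$.

The function $(T-T(w))/(T-T(w'))$ on $\mathscr W$ is a unit with reduction $1$ outside $E$. Its divisor is
$\ol w-\ol{w'}+\Phi$ with $\Phi$ supported in $E$. Regard this as a divisor on $\cC$. Its line bundle is trivial on the
components of $E$, since these lie in $\mathscr W$. It is trivial on the other components, since the function
reduces to $1$ there. Finally, $E$ maps to a point of $Y$.
\end{proof}

Let $\alpha\in(I')^\perp\cap F^1$. Corestriction from a finite extension of $K$ preserves $I'$, and membership in
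$H^1_g$ can be tested after such an extension. So we may assume that there is a point $o\in X(K)$.
Let $a$ and $P$ be as in \S\ref{torsor}. By Lemma \ref{disc} (1), there are a bidisc $U\ni o$ and $u\in A^2(U)$ with
$du=a|_U$. We may assume that $U$ specializes to a single point of $Y$. Let $\sigma_U$ be the flat section given by $u$.

Let $C\in|L|$ be smooth. By Mattuck's theorem $H^1(C,\Q_p(1))=H^1(K,\Q_p(1))$, and $\alpha$ annihilates the Gysin
image of this group. By duality $\alpha|_C=0$. Choose $c_C\in A^2(C^\an)$ with $dc_C=a|_C$, and put
$$h_C(w)=\inv\big((c_C-u)(w)\big)\qquad(w\in(C\cap U)(K)).$$
Let $W_C$ be the $\Q_p$-span of the divisors $w-w'$, where $w,w'$ lie in the core of a disc on $C$ contained in $U$.

\begin{claim}
Let $z_C\in W_C$, almost all zero. Suppose that each $z_C$ has zero class in $H^2(C,\Q_p(1))$ and that
$\sum_Cz_C=0$ as a cycle on $X$. Then $\sum_Ch_C(z_C)=0$.
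\end{claim}
\begin{proof}
Let $Z$ be the union of the curves with $z_C\ne0$. Let $\Sigma\subset Z$ be a finite set which contains the singular
points and the supports of the $z_C$. Let $\tilde\Sigma$ be its preimage in $\coprod C$. By the Gysin sequence,
$z_C$ is the residue of some $f_C\in H^1(C\setminus\Sigma,\Q_p(1))$. Since $\sum z_C=0$, the $f_C$ come from a class
$\xi\in H^3_Z(X,\Q_p(2))$.

On a regular model $\cC$, the class $f_C$ has a divisor with $\Q_p$-coefficients, of degree zero on every vertical curve.
By Lemma \ref{contract}, this divisor is the sum of $\ol{z_C}$, a contracted divisor and a multiple of the special fiber.
We remove the last term by adding a multiple of $\kappa(p)$ to $f_C$. After multiplying everything by a power of $p$,
the class $\xi$ is integral and its reduction modulo $p^n$ lies in $I$ for all $n$. Hence $\langle\alpha,\xi\rangle=0$.

We now compute this pairing in another way. At the points of $\Sigma$ outside $U$, let $u$ be any cochain with $du=a$.
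The curve $Z$ is obtained from $\coprod C$ by pinching $\tilde\Sigma$ to $\Sigma$. By the Mayer--Vietoris sequence,
$\alpha|_Z$ is, up to sign, the image of $(c_C-u)_C$ under
$$H^2(\tilde\Sigma,\Q_p(1))\lra H^3_c(Z\setminus\Sigma,\Q_p(1))\lra H^3(Z,\Q_p(1)).$$
The transpose of this map sends $\xi$ to its residues $(z_C)_C$. Thus $\langle\alpha,\xi\rangle=\pm\sum h_C(z_C)$.
\end{proof}

By the claim, the linear form $\sum h_C$ factors through the map
$$\bigoplus_CW_C\lra\Q_p[U(K)]\oplus\bigoplus_CH^2(C,\Q_p(1)).$$
The space $H^2(C,\Q_p(1))$ is self-dual, and pairing with the class of a point is evaluation at that point.
So there are a function $h:U(K)\to\Q_p$ and classes $\beta_C\in H^2(C,\Q_p(1))$ with
$$h(z)=h_C(z)+\inv\,\beta_C(z)\qquad(z\in W_C).$$
Add to $c_C$ a cocycle representing $\beta_C$, and let $\sigma_C$ be the section of $P_C$ given by the new cochain.
Lemma \ref{disc} (2) gives \eqref{hyp}. By Proposition \ref{alg}, $P$ has a global flat section.
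Lemma \ref{flat} now proves Theorem \ref{deRham}.\qed

\section{The corank of $\CH^2(X,1;\Q_p/\Z_p)$}\label{corank}
\subsection{Statement}
\begin{thm}[Theorem \ref{intro3}]\label{main}
The number $r(X)=\corank N_l(X)$ does not depend on $l\ne p$, and
$$\corank N_p(X)=e(X)+r(X).$$
If $\cX$ is an snc model of $X$, then $r(X)=r(\cX)$.
\end{thm}
We deduce this from Corollary \ref{lower} (1) and Propositions \ref{image} and \ref{upper} below.

\subsection{Image of the boundary map}
\begin{prop}\label{image}
Let $\cX$ be an snc model. For every prime $l$, including $p$, the image of $\partial$ has corank $r(\cX)$.
For $l\ne p$ the kernel of $\partial$ is finite.
\end{prop}
\begin{proof}
Let $l\ne p$. By absolute purity, the localization map $H^3(X,\Lambda_l(2))\to H^4_Y(\cX,\Lambda_l(2))$ sends
$\xi\in N_l(X)$ to the cycle class of $\pm\partial\xi$. So $\ker\partial$ lies in the image of
$H^3(\cX,\Lambda_l(2))=H^3(Y,\Lambda_l(2))$. This group is finite, because $H^q(\ol Y,\Q_l)$ has weights at most $q$.

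Now let $l$ be arbitrary. The Pontryagin dual of $\CH_1(\cX)\ot\Lambda_l$ is $\Hom(\CH_1(\cX),\Z_l)$, and it contains
the forms $(-\cdot Y_i)$. By \eqref{loc}, it suffices to show that each homomorphism $\chi:\CH_1(\cX)\to\Z_l$ kills
$\CH_1(Y)^0$. We will modify $\chi$, allowing values in $\Q_l$, without changing it on $\CH_1(Y)^0$.

\emph{Step 1: we may assume that $\chi$ kills $\Pic^0(\cC)$ for every regular model $\cC\to\cX$ of a curve $C\to X$.}
The map from $\Pic^0(\cC)$ to the rational points of the Jacobian $J$ of $C$ has finite kernel and cokernel.
For $l\ne p$ the assertion follows from Mattuck's theorem. For $l=p$, that theorem gives a unique
$\eta_C\in H^0(C,\Omega^1)$ such that
$$\chi(z)=\Tr_{K_C/\Q_p}\int_z\eta_C\qquad(z\in\Pic^0(\cC)).$$
Here $K_C$ is the constant field of $C$, and the integral is defined by the logarithm of $J$. The form $\eta_C$ is
compatible with extension of $K_C$. On the core of a disc, the integral is computed by the formal primitive of $\eta_C$.
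Indeed, $\D\to J^\an$ extends to the formal N\'eron model \cite{BS}, so the core maps into one residue disc,
where the logarithm is a convergent series.

Let $K'/K$ be finite and let $o\in X(K')$. For $w\in X(K')$ put $h(w)=\chi(\ol w)$, where $\ol w$ is the push-forward
of the corresponding integral point. By Lemma \ref{contract}, $h$ satisfies \eqref{hyp} near $o$ on $X_{K'}$,
with $P=\Omega^1$, $\sigma_U=0$ and $\sigma_C=\eta_C$. Proposition \ref{alg} gives $\eta^o\in H^0(X_{K'},\Omega^1)$ with
$h(w)=h(o)+\Tr_{K'/\Q_p}\int_o^w\eta^o$ near $o$. Applying Lemma \ref{contract} to a small disc, we see that $\eta_C$
is the pull-back of $\eta^o$ for every curve $C$ over $K'$ with a rational point above $o$.

Any two points lie on a smooth ample curve, and restriction of $1$-forms to such a curve is injective.
So $\eta=\eta^o$ does not depend on $o$ or $K'$, and it is defined over $K$. Choose a $0$-cycle $z_0$ of degree one on $X$
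with $\Q$-coefficients. The form
$$z\longmapsto\Tr\int_{z_K-\deg(z_K)z_0}\eta,$$
defined by the logarithm of the Albanese variety, vanishes on vertical cycles. We subtract it from $\chi$.

\emph{Step 2: transversal curves.}
Extend $\chi$ to an unramified extension $K'$ by composing with the norm and dividing by $[K':K]$. In this way we pass
to the strict henselization of $R$, and assume that $\F$ is algebraically closed. By Galois symmetry, elements of
$\CH_1(Y)^0$ remain orthogonal to all components. By Step 1, every $\cC$ carries a vertical $\Q_l$-divisor $Z_\cC$ with
$\chi(z)=(Z_\cC\cdot z)$ for $z\in\Pic(\cC)$.

Call an integral horizontal curve $\gamma\subset\cX$ \emph{transversal to $Y_i$} if $(\gamma\cdot Y_j)=\delta_{ij}$ for all $j$.
We claim that $\chi(\gamma)$ depends only on $i$. It suffices to compare two such curves $\gamma,\gamma'$ through distinct
points $y,y'$. Choose a smooth connected curve $E\subset Y_i$ through $y$ and $y'$. In the semilocal ring of $\cX$ at $y,y'$,
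choose a function which vanishes on $\gamma$ and $\gamma'$ and restricts to an equation of $E$ on $Y_i$.
This is possible because $\gamma$ and $\gamma'$ meet $Y_i$ in reduced points of $E$.
The closure of its zero locus is an integral surface which is regular at $y$ and $y'$. Let $\cC$ be a desingularization,
isomorphic to it over the regular locus. On $\cC$, both $\gamma$ and $\gamma'$ meet only the component $E$, and transversally.
So $\chi(\gamma)$ and $\chi(\gamma')$ both equal the coefficient of $E$ in $Z_\cC$.

Subtracting a combination of the forms $(-\cdot Y_i)$, we may assume that $\chi$ vanishes on all transversal curves.

\emph{Step 3: $\chi$ vanishes on $\CH_1(Y)$.}
This group is generated by smooth connected curves $E\subset Y_i$ lying in no other component. By Bertini's theorem,
a general hypersurface of large degree through $E$ cuts each $Y_j$ in a generically reduced curve, and contains no
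component of any $Y_j\cap Y_k$. Lift it to $R$ and intersect it with $\cX$. Let $\cC$ be a desingularization of the
component which contains $E$.

If a vertical curve of $\cC$ is not contracted in $\cX$, then $\cC$ contains a transversal curve through its general point.
Its coefficient in $Z_\cC$ is therefore zero. So $Z_\cC$ is supported on contracted curves. It is also orthogonal to these
curves, since they have zero image in $\CH_1(\cX)$. Their intersection matrix is negative definite, so $Z_\cC=0$.
Hence $\chi(E)=0$.
\end{proof}

\subsection{Upper bound}
\begin{prop}\label{upper}
There are a surface $X_1$, obtained from $X$ by successively blowing up closed points, and an snc model $\cX_1$ of $X_1$
such that $\corank N_p(X_1)\le e(X_1)+r(\cX_1)$.
\end{prop}
The proof uses three lemmas. On any scheme, let $\mathscr G_n$ be the complex of \'etale sheaves $p^n:\Gm\to\Gm$
in degrees $0$ and $1$. We write $H^*(\cX,\Z_p(1))$ for the cohomology of $R\varprojlim R\Gamma(\cX,\mathscr G_n)$.
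Let $\theta\in H^1(R,\Z_p)$ be the character which sends the Frobenius to $1$.

\begin{lem}\label{extend}
There are $X_1$ and $\cX_1$ as above such that $H^1_g(K,H^2(\ol X_1,\Q_p(1)))$ lies in the image of
$H^3(\cX_1,\Z_p(1))\ot\Q$.
\end{lem}
\begin{proof}
First suppose that $j:X\to\cX$ is a strictly semistable model. Then $H^1_g(K,V(1))$ lies in the image of
$H^3(\cX,\tau_{\le1}Rj_*\Z_p(1))\ot\Q$. For odd $p$ this is \cite[Thm.~2.2.1]{SS2}. For $p=2$ it follows from two facts.
The space $H^1_g$ lies in the image of log syntomic cohomology for all $p$ (the theorem of Langer and Nekov\'a\v r;
see \cite[Rem.~2.2.4]{SS2} and \cite[Thm.~A]{NN}). The syntomic complex of weight $1$ agrees with its truncation
$\tau_{\le1}$ up to a bounded power of $p$ (\cite[Prop.~3.12]{CN}, \cite[\S2.1]{EN}).

The divisor sequence $0\to\Gm\to j_*\Gm\to\bigoplus\Z_{Y_i}\to0$ gives triangles
$$\mathscr G_n\lra\tau_{\le1}Rj_*\mu_{p^n}\lra\bigoplus_i(\Z/p^n)_{Y_i}[-1].$$
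The eigenvalues of Frobenius on $H^q(\ol Y_i,\Q_p)$ occur in crystalline cohomology, so they have weight $q$.
Hence $H^2(Y_i,\Q_p)=0$. This proves the lemma in the semistable case, with $\cX_1=\cX$.

In general, take a model $\cX_0$ of $X$ and an alteration $\cX'\to\cX_0$ with $\cX'$ projective and strictly semistable
over a finite extension of $R$ \cite[Thm.~6.5]{dJ}. By the flattening theorem of Raynaud and Gruson and \S\ref{boundary},
there is a birational morphism $\cX_1\to\cX_0$ from an snc model, over which the strict transform $\cX_1'$ of $\cX'$
is finite and flat. Let $\alpha\in H^1_g(K,V(1))$. Its pull-back extends to $\cX'$, and hence to $\cX_1'$.
Taking the norm, we extend a nonzero multiple of $\alpha|_{X_1}$ to $\cX_1$.

The rest of $H^2(\ol X_1,\Q_p(1))$ is the Artin representation spanned by the exceptional curves. Its $H^1_g$ consists of
the unramified classes \cite[\S3]{BK}. These are spanned by the $c_1(M)\cup\theta$ with $M\in\Pic(X_1)$,
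and they extend because $\cX_1$ is regular.
\end{proof}

\begin{lem}\label{vertical}
Let $\cX$ be an snc model. There is a linear map
$$H^3(\cX,\Z_p(1))\ot\Q\lra\Hom(\CH_1(Y)^0,\Q_p)$$
whose kernel restricts on $X$ into $N_p(X)^\perp$.
\end{lem}
\begin{proof}
For an integral curve $E\subset Y$ with normalization $\tilde E$, we have the trace isomorphism
$H^3(\tilde E,\mathscr G_n)=H^2(\tilde E,W_n\Omega^1_{\log})\cong\Z/p^n$. So a class $\alpha\in H^3(\cX,\Z_p(1))$ defines
$\alpha(E)\in\Z_p$. For $E\subset Y_i$, this is the trace of $\alpha|_{Y_i}\cup c_1(E)$, by the Gysin formalism of \cite{Gr}.
Hence $\alpha(-)$ factors through $\CH_1(Y)$. The class $c_1(\O(Y_i))\cup\theta$ vanishes on $X$ and gives
the form $\pm(-\cdot Y_i)$. It therefore suffices to prove that, if $\alpha(E)=0$ for all $E$, then $\alpha$ vanishes in
$H^3(C,\mu_{p^n})$ for every reduced curve $C\subset X$ and every $n$.

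Let $\cC$ be the closure of $C$, and let $i:Z\to\cC$ be its reduced special fiber, with ideal $\mathscr I$.
The $p$-cohomological dimension of $Z$ is at most $2$. By proper base change,
$H^3(\cC,\mathscr G_n)=H^2(Z,i^*\Gm/p^n)$. The kernel of $i^*\Gm/p^n\to\mathbb G_{\mathrm m,Z}/p^n$ is a quotient of
$(1+\mathscr I)/(1+\mathscr I^k)$ for large $k$, by Hensel's lemma. This sheaf is an iterated extension of coherent sheaves
on a curve, so it has no $H^2$. As $H^2$ is right exact on $p$-primary torsion sheaves, we get
$H^3(\cC,\mathscr G_n)=H^2(Z,\Gm/p^n)$.

The map from $\Gm/p^n$ on $Z$ to the direct image of $\Gm/p^n$ on the normalization has kernel and cokernel with finite support.
The stalks of the cokernel are torsion quotients of the $\ol\F$-points of connected commutative algebraic groups.
They have no $H^1$ by Lang's theorem. So $H^3(\cC,\mathscr G_n)$ injects into
$\bigoplus_{E\subset Z}H^3(\tilde E,\mathscr G_n)$. Thus $\alpha$ vanishes on $\cC$, and hence on $C$.
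\end{proof}

\begin{lem}\label{top}
We have $N_p(X)^\perp+F^1=H^3(X,\Q_p(1))$.
\end{lem}
\begin{proof}
Let $C\subset X$ be a smooth hyperplane section. By hard Lefschetz and $H^2(K,\Q_p)=0$, the classes $[C]\cup\psi$ with
$\psi\in H^1(X,\Z_p)$ span $H^3(X,\Q_p(1))/F^1$. By Saito's class field theory \cite{Sa}, the kernel of the norm
$SK_1(C)\to K^\times$ has finite image in $\pi_1^{\mathrm{ab}}(C)$. So the character of $SK_1(C)$ given by $\psi$ factors
through the norm. Multiply $\psi$ by a nonzero integer and subtract a class from $H^1(K,\Z_p)$. We may then assume that
this character is zero, so that $\psi$ vanishes at every closed point of $C$.

Let $\xi\in N_p(X)$. Then $\xi|_C$ is Zariski locally trivial, so it is a sum of Gysin images from closed points.
Hence $\langle[C]\cup\psi,\xi\rangle=\langle\psi|_C,\xi|_C\rangle=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
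Take $\cX_1$ from Lemma \ref{extend}, and work on $X_1$. By Lemma \ref{vertical}, $N_p(X_1)^\perp$ contains a subspace of
$H^1_g$ of codimension at most $r(\cX_1)$. The codimension of $H^1_g$ in $F^1$ is $e(X_1)$ by \S\ref{BK}.
We conclude by Lemma \ref{top}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Take $\cX_1$ from Proposition \ref{upper}. By Proposition \ref{image}, $\corank N_l(X_1)=r(\cX_1)$ for $l\ne p$.
By the same proposition and Corollary \ref{lower} (1), we have $\corank N_p(X_1)\ge e(X_1)+r(\cX_1)$.
Equality holds by Proposition \ref{upper}. This proves the first sentence of the theorem for $X_1$.

Blowing up a closed point $w$ adds the summand $K(w)^\times\ot\Lambda_l$ to $N_l$. Its corank is $1$ for $l\ne p$ and
$[K(w):\Q_p]+1$ for $l=p$. At the same time $e$ increases by $[K(w):\Q_p]$. So the statement descends to $X$.
The last sentence of the theorem is part of Proposition \ref{image}.\qed

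\section{Surfaces with infinite $p$-primary torsion}\label{surfaces}
\subsection{Generic surfaces}
\begin{thm}[Theorem \ref{intro1}]\label{generic}
Let $X\subset\P^3_K$ be a generic surface of degree $d\ge5$. Then
$$\corank\CH_0(X)[l^\infty]=\begin{cases}\delta_d[K:\Q_p]+r(X)-1&(l=p),\\ r(X)-1&(l\ne p).\end{cases}$$
\end{thm}
\begin{proof}
Here $H^3(X,\Q_l(2))=H^1(K,H^2(\ol X,\Q_l(2)))$. By \cite[Thm.~3.1]{AS}, the regulator of $\CH^2(X,1)$ has zero primitive
part. That theorem holds for every $l$ and needs no assumption on the reduction. So the image of the regulator spans the
subspace $H^1(K,\Q_l(1))$ given by the hyperplane class. The first term of \eqref{bloch} therefore has corank $1$ for
$l\ne p$, and $[K:\Q_p]+1$ for $l=p$. Now apply Theorem \ref{main}, with
$$b_2-1-p_g=(d-1)(d^2-3d+3)-\binom{d-1}3=\delta_d.\qedhere$$
\end{proof}
\begin{rem}
The primitive part of the $p$-adic regulator also vanishes for Asakura's quintic, over every $K$
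\cite[Lem.~3.2.2, Prop.~4.2.1]{A}. So its $p$-primary torsion has corank exactly
$48[K:\Q_p]+\operatorname{rank}\Pic(X_\F)-1$.
\end{rem}

\subsection{Surfaces with one transcendental parameter}
We combine the spreading argument of \cite[\S3]{AS} with a comparison of weights.

\begin{lem}\label{product}
Let $C,C'$ be smooth projective geometrically connected curves over $K$, with $C$ defined over a number field in $K$.
Let $B$ be an abelian subvariety of the Jacobian of $C'$. Suppose that, over $\ol K$,
\begin{enumerate}
\item[(i)] no nonzero abelian subvariety of $B$ is isogenous to one defined over $\ol\Q$;
\item[(ii)] every simple factor of the Jacobian of $C$ has dimension greater than $\dim B$.
\end{enumerate}
Then the regulator $\CH^2(C\times C',1)\to H^1(K,H^1(\ol C,\Q_p)\ot H^1(\ol B,\Q_p)(2))$ is zero.
\end{lem}
\begin{proof}
Take an element of $\CH^2(C\times C',1)$. Spread it out, together with $C'$ and $B$, over a smooth geometrically connected
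variety $T$ over a number field $k$, with $k(T)\subset K$ and $C$ defined over $k$. Let $\mathbb L$ be the local system formed by
the $H^1$ of the fibers of $B$, and put $\mathbb V=H^1(\ol C)\ot\mathbb L$. The cycle class has no component in degree $0$ on $T$,
by weights. So the regulator is the pull-back of a class in $H^1(T,\mathbb V(2))$.

By (i) and the theorem of the fixed part, $\mathbb L$ has no geometric invariants. Hence $H^1(T,\mathbb V(2))$ injects into
$H^1(T_\C,\mathbb V(2))$. It injects further into $H^1(S,\mathbb V(2))$, where $S\subset T_\C$ is a smooth affine curve whose
fundamental group surjects onto that of $T_\C$. On $S$ our class is the Betti class of a higher Chow cycle. It is therefore
given by a morphism of rational mixed Hodge structures
$$\phi:H_1(C_\C,\Q)(-2)\lra H^1(S,\mathbb L),$$
whose source is pure of weight $3$.

Let $j:S\to\ol S$ be the smooth compactification. There is an exact sequence of mixed Hodge structures
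$$0\lra H^1(\ol S,j_*\mathbb L)\lra H^1(S,\mathbb L)\lra\bigoplus_{s\in\ol S\setminus S}(R^1j_*\mathbb L)_s ,$$
whose first term is pure of weight $2$ \cite{Zu,MS}. Each summand on the right has dimension at most $2\dim B$.
By (ii), the simple constituents of the source of $\phi$ have larger dimension. So $\phi$ lands in the first term,
and it vanishes because the weights differ.
\end{proof}

\begin{cor}
Let $C$ be a curve of genus $g\ge2$ over a number field in $K$, whose Jacobian has no elliptic factor over $\ol\Q$.
Let $E$ be an elliptic curve over $K$ with transcendental $j$-invariant. Then $\CH_0(C\times E)[p^\infty]$ has corank at least
$3g[K:\Q_p]$.
\end{cor}
\begin{proof}
Apply Lemma \ref{product}, Corollary \ref{lower} (2) and \eqref{dim} to $W=H^1(\ol C)\ot H^1(\ol E)$.
\end{proof}

\begin{thm}[Theorem \ref{intro2}]\label{explicit}
Let $t\in K$ be transcendental over $\Q$. For the smooth quintic surface
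$$X:\ y(x^2-y^2)(x^2-ty^2)=z^5-zw^4-w^5$$
over $K$, the corank of $\CH_0(X)[p^\infty]$ is at least $21[K:\Q_p]$.
\end{thm}
\begin{proof}
Consider the smooth plane quintics
$$C:\ v^5=z^5-zw^4-w^5,\qquad C':\ u^5=y(x^2-y^2)(x^2-ty^2).$$
As in the construction of Shioda and Katsura \cite{SK}, the map $(vx:vy:uz:uw)$ makes $X$ birational to the quotient of
$C\times C'$ by $\mu_5$, acting diagonally on $u$ and $v$.

The polynomial $z^5-z-1$ has Galois group $S_5$. By Zarhin's theorem \cite{Za}, the Jacobian of $C$ has geometric endomorphism
ring $\Z[\zeta_5]$. So it is absolutely simple, of dimension $6$. The forms $x^a\,dx/u^j$ with $2\le j\le4$ and $0\le a\le j-2$
are a basis of the regular $1$-forms on $C'$, and likewise for $C$. Let $B$ be the part of the Jacobian of $C'$ on which
$x\mapsto-x$ acts by $-1$. It corresponds to
$$(j,a)=(2,0),\ (3,0),\ (4,0),\ (4,2).$$
So $\dim B=4$, and condition (ii) of Lemma \ref{product} holds.

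We check (i). The largest abelian subvariety of $B$ isogenous to one over $\ol\Q$ is stable under $\Z[\zeta_5]$.
So its dimension is $0$, $2$ or $4$. It cannot be $2$, because a stable complement would have complex multiplication and
would also be defined over $\ol\Q$. Suppose that it is $4$. The quotient of $C'$ by $x\mapsto-x$ is the curve $u^5=(s-1)(s-t)$,
which is geometrically isomorphic to $u^5=s(s-1)$. So the whole Jacobian of $C'$ is defined over $\ol\Q$.
By Torelli's theorem so is $C'$, together with its automorphisms. The branch points $\infty,\pm1,\pm\sqrt t$ of $C'\to C'/\mu_5$
then have algebraic cross ratios. This contradicts the choice of $t$.

Put $W=(H^1(\ol C,\Q_p)\ot H^1(\ol B,\Q_p))^{\mu_5}$. It is a direct summand of the second cohomology of $C\times C'$.
It contains no divisor classes, by (ii). The graph of the rational map $C\times C'\dashrightarrow X$ therefore induces a surjection
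$V\to W$, compatible with regulators. By Lemma \ref{product}, the regulator $\CH^2(X,1)\to H^1(K,W(2))$ is zero.

Each of the four nontrivial characters of $\mu_5$ has multiplicity $3$ in $H^1(\ol C)$ and $2$ in $H^1(\ol B)$. So $\dim W=24$.
The space $\Fil^2D_\dR(W)$ is spanned by the products of a form of index $j$ on $C$ and a form of index $5-j$ on $B$.
There is one such product for $j=2$, and there are two for $j=3$. By \eqref{dim}, $\dim H^1_e(K,W(2))=21[K:\Q_p]$.
Corollary \ref{lower} (2) finishes the proof.
\end{proof}

\end{document}
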